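\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}
\let\Re\undefined
\let\Im\undefined
\DeclareMathOperator{\Re}{Re}
\DeclareMathOperator{\Im}{Im}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator*{\Res}{Res}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[The Burgess Exponent in the Level Aspect]{Spectral Reciprocity: The Burgess Exponent in the Level Aspect}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove $L(1/2,\sigma)\ll q^{3/16+\varepsilon}$ for cusp forms $\sigma$ on $\mathrm{PGL}_2/\mathbb{Q}$ of prime conductor $q$, outside a set with only $O_\varepsilon(\log\log Q)$ members of analytic conductor at most $Q$.
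The same holds at squarefree conductor for forms spherical at infinity.
Outside the same set, triple product $L$-functions at prime conductor satisfy the corresponding bound $q^{3/4+\varepsilon}$.
No unproved hypothesis is used.
There are two ingredients.
The first is a sharp bound, valid at each of these levels, for the fourth moment twisted by the square of an arbitrary Dirichlet polynomial of length $q^{1/4}$.
The second is that only boundedly many forms with squarefree conductor and analytic conductor between $Q$ and $Q^2$ lack an optimal amplifier.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
The Burgess exponent $3/16$ is the natural goal of spectral reciprocity in the level aspect. We show that it is attained, unconditionally, outside a set of newforms as thin as the set of exceptional characters in the Landau--Page theorem.

Let $\sigma$ be a cuspidal representation of $\mathrm{PGL}_2/\mathbb{Q}$ of conductor $q$. Duke, Friedlander, and Iwaniec \cite{DFI94} first improved the convexity bound $L(1/2,\sigma)\ll q^{1/4+\varepsilon}$. The strongest later estimates rest on the reciprocity formula of Blomer and Khan \cite{BK19}, which has the shape
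\begin{equation}\label{eq:shape}
\sum_{\sigma\text{ of level }q}\lambda_\sigma(n)L(1/2,\sigma)^4
\ \rightsquigarrow\
\Big(\frac qn\Big)^{1/2}\sum_{\sigma\text{ of level }n}\lambda_\sigma(q)L(1/2,\sigma)^4 .
\end{equation}
Let $\vartheta=7/64$ be the Kim--Sarnak exponent \cite{Kim03}. Formula \eqref{eq:shape} has been used in two ways.
\begin{itemize}
\item[\textbf{(1)}] \textbf{The fifth moment.}
Following K{\i}ral and Young \cite{KY21}, one sums \eqref{eq:shape} over $n\leq q^{1/2}$. This gives the exponent $(1+\vartheta)/5$ at prime level \cite{BK19}, and at squarefree and prime-power levels by the work of Yang \cite{Yan25}. Blomer, Humphries, Khan, and Milinovich \cite{BHKM20} obtained $1/5+\vartheta/15$ for Maass forms of prime level. Even a sharp bound for the fifth moment gives only $1/5$.

\item[\textbf{(2)}] \textbf{Amplification.}
The amplifier built from $\lambda_\sigma(p)^2-\lambda_\sigma(p^2)=1$ gives the exponent $1/4-(1-2\vartheta)/24$ \cite[Theorem~4]{BK19}. For triple products it gives $1-(1-2\vartheta)/6$ \cite[\S1.2]{Yan25}. Blomer and Khan point out that an optimal amplifier would give $1/4-(1-2\vartheta)/16$, which they regard as the limit of present methods \cite[\S1.2]{BK19}.
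\end{itemize}

Two open problems therefore separate \eqref{eq:shape} from the exponent $3/16$. One is the Ramanujan conjecture for the forms on the right-hand side. The other is a lower bound for the Hecke eigenvalues of $\sigma$ at integers up to $q^{1/4}$. We deal with them as follows.
\begin{itemize}
\item We remove the Ramanujan conjecture from the amplified moment entirely, with no exceptional levels (Theorem~\ref{thmB}).
\item We prove that an optimal amplifier exists for all but $O_\varepsilon(1)$ forms of analytic conductor between $Q$ and $Q^2$ (Theorem~\ref{thmC}).
\end{itemize}

\subsection{The Burgess Exponent}
Let $\mathcal{A}$ be the set of cuspidal automorphic representations of $\mathrm{PGL}_2/\mathbb{Q}$. For $\sigma\in\mathcal{A}$, write $q_\sigma$ for its conductor and $C(\sigma)=q_\sigma C_\infty(\sigma)$ for its analytic conductor. Let $\mathcal{A}^\flat$ be the subset on which $q_\sigma$ is squarefree.

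\begin{thmx}\label{thmA}
For every $\varepsilon>0$ there is a set $\mathcal{E}_\varepsilon\subset\mathcal{A}^\flat$ with
\begin{equation}\label{eq:sparse}
\#\{\sigma\in\mathcal{E}_\varepsilon:\ Q<C(\sigma)\leq Q^2\}\ll_\varepsilon1\qquad(Q\geq2),
\end{equation}
such that the following hold for all $\sigma\in\mathcal{A}^\flat\setminus\mathcal{E}_\varepsilon$ with $C_\infty(\sigma)\leq T$.
\begin{itemize}
\item[(i)] If $q_\sigma$ is prime, or if $\sigma_\infty$ is spherical, then
\[
L(1/2,\sigma)\ll_{T,\varepsilon}q_\sigma^{3/16+\varepsilon}.
\]
\item[(ii)] If $q_\sigma$ is prime and $g$ is a holomorphic Hecke cusp form for $\mathrm{SL}_2(\mathbb{Z})$, then
\[
L(1/2,g\times g\times\sigma)\ll_{g,T,\varepsilon}q_\sigma^{3/4+\varepsilon}.
\]
\end{itemize}
\end{thmx}
The proof is completed in \S\ref{sec:final}.

By \eqref{eq:sparse}, there are $O_\varepsilon(\log\log Q)$ exceptions with $C(\sigma)\leq Q$. The number of newforms of a fixed weight and prime level at most $Q$ has order $Q^2/\log Q$. Moment bounds alone are far weaker here: a sharp eighth moment over all levels still allows about $Q^{1/2}$ central values of size $Q^{3/16}$.

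\begin{remark}
We are not able to show that $\mathcal{E}_\varepsilon$ is finite, and we obtain no new exponent for its members. The Burgess bound for every newform thus remains open. The set $\mathcal{E}_\varepsilon$ is defined in \S\ref{sec:amp} by a condition on $\lambda_\sigma(p)^2$ at small primes, with no reference to central values.
\end{remark}

Because the exceptions are so few, they disappear from products and from high moments. The next two statements have no exceptional set.

\begin{cor}\label{cor:abelian}
For every $\varepsilon>0$ there is $c>0$ with the following property. If $q$ is prime and $A$ is a quotient of $J_0(q)$ over $\mathbb{Q}$ of dimension $d$, then its Hasse--Weil $L$-function satisfies
\[
|L(A,1)|\leq q^{c}\big(c\,q^{3/16+\varepsilon}\big)^{d}.
\]
\end{cor}
The conductor of $A$ is $q^d$. Hence, for large $q$, every such $A$ of dimension at least $c/\varepsilon$ satisfies $|L(A,1)|\leq(q^d)^{3/16+3\varepsilon}$.

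\begin{cor}\label{cor:sixteen}
We have
\[
\sum_{\substack{\sigma\in\mathcal{A},\ C_\infty(\sigma)\leq T\\ q_\sigma\leq Q\ \mathrm{prime}}}L(1/2,\sigma)^{16}\ll_{T,\varepsilon}Q^{7/2+\varepsilon}.
\]
\end{cor}

\subsection{The Amplified Moment and Optimal Amplifiers}
Let $\pi$ be either $\mathbf{1}\boxplus\mathbf{1}\boxplus\mathbf{1}$ or $\Ad g$, with $g$ as in Theorem~\ref{thmA}. Put $\Pi=\pi\boxplus\mathbf{1}$ and
\[
\mathcal{L}(\sigma):=L(1/2,\Pi\times\sigma)=L(1/2,\pi\times\sigma)L(1/2,\sigma).
\]
Thus $\mathcal{L}(\sigma)$ is $L(1/2,\sigma)^4$ or $L(1/2,g\times g\times\sigma)$. It is nonnegative; in the second case this follows from \cite{Lap03,LR03}. We work in two settings.
\begin{itemize}
\item[(P)] The level $q$ is prime, and $\mathcal{F}(q,T)$ consists of all $\sigma\in\mathcal{A}$ with $q_\sigma=q$ and $C_\infty(\sigma)\leq T$.
\item[(S)] The level $q$ is squarefree, $\pi=\mathbf{1}\boxplus\mathbf{1}\boxplus\mathbf{1}$, and $\mathcal{F}(q,T)$ consists of those $\sigma$ as above for which $\sigma_\infty$ is spherical.
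\end{itemize}

\begin{thmx}\label{thmB}
In either setting, for $L\geq1$ and arbitrary complex numbers $x_\ell$,
\[
\sum_{\sigma\in\mathcal{F}(q,T)}\mathcal{L}(\sigma)\Big|\sum_{\substack{\ell\leq L\\(\ell,q)=1}}x_\ell\lambda_\sigma(\ell)\Big|^2
\ll_{\pi,T,\varepsilon}(qL)^\varepsilon\big(q+q^{1/2}L^2\big)\sum_{\ell\leq L}|x_\ell|^2 .
\]
\end{thmx}
This is proved in \S\ref{sec:proofB}. It has Lindel\"of strength on average for $L\leq q^{1/4}$. For Dirichlet $L$-functions, the same length was reached in \cite{BHKM20}.

\begin{thmx}\label{thmC}
For every $\varepsilon>0$ there is a set $\mathcal{E}'_\varepsilon\subset\mathcal{A}^\flat$ satisfying \eqref{eq:sparse} such that, for $\sigma\in\mathcal{A}^\flat\setminus\mathcal{E}'_\varepsilon$ and $1\leq L\leq C(\sigma)$,
\[
\sum_{\substack{\ell\leq L\\(\ell,q_\sigma)=1}}\lambda_\sigma(\ell)^2\gg_\varepsilon L\,C(\sigma)^{-\varepsilon}.
\]
\end{thmx}
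This is proved in \S\ref{sec:proofC}. The implied constants do not depend on $\sigma_\infty$.

\subsection{Outline of the Argument}
Expanding the square in Theorem~\ref{thmB} and applying \eqref{eq:shape} produces a sum over all levels $n\leq L^2$. We separate $\lambda_\sigma(q)$ from the central values by Cauchy--Schwarz. This use of the average over $n$ is due to \cite{BHKM20}, where a sixth moment reduces $\vartheta$ to $\vartheta/3$ in the fifth moment. To remove $\vartheta$ one needs the eighth moment.

We derive that moment from Young's large sieve for rational numbers \cite{You22}, which is the deepest outside input besides \eqref{eq:shape}. At a fixed point of the modular surface, a form of level $n$ is a function on $\mathbb{P}^1(\mathbb{Z}/n\mathbb{Z})$. A low horocycle evaluates this function at rationals of bounded height, so Young's inequality can be applied at each point.

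Theorem~\ref{thmC} is a statement of Linnik type, in the line of Duke--Kowalski \cite{DK00} and Kowalski--Michel \cite{KM02}. If $\lambda_\sigma(p)$ is usually small, then the coefficients of $\Ad\sigma$ correlate with one fixed sequence. Near orthogonality limits the number of such $\sigma$. To get a bounded number rather than $Q^\varepsilon$, we insert Selberg sieve weights, as is done for log-free zero density estimates \cite{BTZ22}.

\subsection{Organization}
Part~1 proves the mean value estimates needed on the dual side. Part~2 combines them with reciprocity, constructs the amplifiers, and deduces the main results.

\subsection{Notation}\label{sec:notation}
We write $L(s,\sigma)=\sum_n\lambda_\sigma(n)n^{-s}$. The coefficients are real and satisfy $|\lambda_\sigma(n)|\leq\tau(n)n^\vartheta$, where $\tau$ is the divisor function. We have $C_\infty(\sigma)\asymp(1+|t|)^2$ for spectral parameter $t$, and $C_\infty(\sigma)\asymp k^2$ for weight $k$. We use the standard bounds \cite{HL94,Li10}
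\begin{equation}\label{eq:adjoint}
C(\sigma)^{-\varepsilon}\ll L(1,\Ad\sigma)\ll C(\sigma)^\varepsilon,\qquad
R_\sigma:=\Res_{s=1}\sum_n\frac{\lambda_\sigma(n)^2}{n^s}\ll C(\sigma)^\varepsilon .
\end{equation}
The letter $\chi$ denotes a primitive Dirichlet character, possibly trivial, and $f_\chi$ is its conductor. The number $\varepsilon>0$ is arbitrarily small and may change between lines. Implied constants may depend on $\varepsilon$ and $\pi$.

\part{Mean Values over the Level}

\section{From Rational Numbers to Cusp Forms}
We use Young's theorem \cite[Theorem~1.3]{You22} in its dual form. For $N,X\geq1$ and complex numbers $\beta_\chi$,
\begin{equation}\label{eq:young}
\sum_{\substack{c,d\in\mathbb{Z},\ (c,d)=1\\0<|cd|\leq X}}\Big|\sum_{f_\chi\leq N}\beta_\chi\chi(c)\overline{\chi}(d)\Big|^2
\ll(N^2+X)^{1+\varepsilon}\sum_\chi|\beta_\chi|^2 .
\end{equation}

\subsection{Primitive Functions on the Projective Line}
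Give $\mathbb{P}_n:=\mathbb{P}^1(\mathbb{Z}/n\mathbb{Z})$ the uniform probability measure. Call a function on $\mathbb{P}_n$ \emph{primitive} if, for each prime $p\mid n$, it sums to zero on every fiber of $\mathbb{P}_n\to\mathbb{P}_{n/p}$. The space of primitive functions is the tensor product of the corresponding spaces for the prime powers $p^e\,\|\,n$.

For coprime positive integers $a,b$, define on coprime pairs $(c,d)$ the function
\[
E_{a,b,\chi}(c,d):=(ab)^{1/2}\,\mathbf{1}_{a\mid c}\,\mathbf{1}_{b\mid d}\,\chi(c/a)\overline{\chi}(d/b).
\]

\begin{lemma}\label{lem:expansion}
Every primitive function $F$ on $\mathbb{P}_n$ has an expansion
\[
F(c:d)=\sum_{abf_\chi\mid n}\gamma(a,b,\chi)E_{a,b,\chi}(c,d),\qquad
\sum_{abf_\chi\mid n}\frac{n}{abf_\chi}|\gamma(a,b,\chi)|^2\ll n^\varepsilon\|F\|^2 .
\]
\end{lemma}

\begin{proof}
A product of functions $E$ belonging to distinct primes is again such a function, up to a constant of modulus one. It therefore suffices to treat $n=p^e$ with $e\geq1$, provided that $\gamma$ is linear in $F$ and $n^\varepsilon$ is replaced by an absolute constant. The general case follows by taking tensor products.

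The group $(\mathbb{Z}/p^e\mathbb{Z})^\times$ acts by $(c:d)\mapsto(uc:d)$ and preserves primitivity. Let $F=\sum_\chi F_\chi$ be the orthogonal decomposition into eigenfunctions. The orbits are the sets $O_j$, $|j|\leq e$, on which
\[
\min\{v_p(c),e\}-\min\{v_p(d),e\}=j .
\]
The measure of $O_j$ is $\asymp p^{-|j|}$, and its stabilizer consists of the units $u\equiv1\pmod{p^{e-|j|}}$.

Suppose $f_\chi=p^f>1$. Then $F_\chi$ vanishes on $O_j$ when $f>e-|j|$. Otherwise $F_\chi\mathbf{1}_{O_j}$ is a multiple of $E_{p^j,1,\chi}$ if $j\geq0$, and of $E_{1,p^{-j},\chi}$ if $j\leq0$. These functions are supported on $O_j$ and have norm $\asymp1$. When $f<e-|j|$ they factor through $\mathbb{P}_{p^{e-1}}$, so their coefficients vanish by primitivity. Only terms with $abf_\chi=p^e$ remain, and they contribute $O(\|F_\chi\|^2)$.

Now let $\chi$ be trivial. The invariant functions on $\mathbb{P}_{p^e}$ and $\mathbb{P}_{p^{e-1}}$ form spaces of dimensions $2e+1$ and $2e-1$. Hence the primitive invariant functions are spanned by
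\[
G_+=\mathbf{1}_{p^e\mid c}-\delta\,\mathbf{1}_{p^{e-1}\mid c},\qquad
G_-=\mathbf{1}_{p^e\mid d}-\delta\,\mathbf{1}_{p^{e-1}\mid d},
\]
where $\delta=1/(p+1)$ for $e=1$ and $\delta=1/p$ for $e\geq2$. We have $\|G_\pm\|^2\asymp p^{-e}$. The cosine of the angle between them is $-1/p$ for $e=1$, and zero otherwise. Thus $F_\chi=\alpha_+G_++\alpha_-G_-$ with $|\alpha_\pm|^2\ll p^e\|F\|^2$. The coefficients with $ab=p^e$ then satisfy $|\gamma|^2\ll\|F\|^2$. Those with $ab=p^{e-1}$ satisfy $p|\gamma|^2\ll\|F\|^2$, since $\delta\leq1/p$.
\end{proof}

\begin{lemma}\label{lem:projective}
Let $F_n$ be a primitive function on $\mathbb{P}_n$ for each $n\leq N$. For $X\geq1$,
\[
\sum_{\substack{(c,d)=1\\|cd|\leq X}}\Big|\sum_{n\leq N}F_n(c:d)\Big|^2\ll(N^2+X)^{1+\varepsilon}\sum_{n\leq N}\|F_n\|^2 .
\]
\end{lemma}

\begin{proof}
The four pairs with $cd=0$ are handled by Cauchy--Schwarz, because $\sum_{n\leq N}|\mathbb{P}_n|\ll N^2$. For the others, let $\gamma_n$ be the coefficients of $F_n$ in Lemma~\ref{lem:expansion}, and put $\Gamma=\sum_n\gamma_n$. For fixed $(a,b,\chi)$, the ratio $n/(abf_\chi)$ runs over positive integers at most $N$. Cauchy--Schwarz therefore gives
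\[
\sum_{a,b,\chi}|\Gamma(a,b,\chi)|^2\ll N^\varepsilon\sum_n\|F_n\|^2 .
\]
For each $(c,d)$, only $O(X^\varepsilon)$ pairs $(a,b)$ contribute. After writing $c=ac'$ and $d=bd'$, the sum is thus
\[
\ll X^\varepsilon\sum_{ab\leq\min\{N,X\}}ab\sum_{\substack{(c',d')=1\\0<|c'd'|\leq X/ab}}
\Big|\sum_{f_\chi\leq N/ab}\Gamma(a,b,\chi)\chi(c')\overline{\chi}(d')\Big|^2 .
\]
Apply \eqref{eq:young}, and note that $ab\big((N/ab)^2+X/ab\big)\leq N^2+X$.
\end{proof}

\subsection{Folding a Horocycle}
\begin{prop}\label{prop:sieve}
For $N,T,X\geq1$ and complex numbers $\alpha_m$,
\[
\sum_{\substack{q_\sigma\leq N\\C_\infty(\sigma)\leq T}}\Big|\sum_{m\leq X}\alpha_m\lambda_\sigma(m)\Big|^2
\ll T^{2+\varepsilon}(N^2+X)^{1+\varepsilon}\sum_{m\leq X}|\alpha_m|^2 .
\]
\end{prop}

\begin{proof}
By duality and dyadic subdivision, it is enough to prove
\begin{equation}\label{eq:dualsieve}
S:=\sum_{X/2<m\leq X}\Big|\sum_\sigma\beta_\sigma\lambda_\sigma(m)\Big|^2
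\ll T^{2+\varepsilon}(N^2+X)^{1+\varepsilon}\sum_\sigma|\beta_\sigma|^2 .
\end{equation}
Put $G=\mathrm{PSL}_2(\mathbb{R})$, with Iwasawa coordinates $n(x)a(y)k$. Fix $W\in C_c^\infty(\mathbb{R}^\times)$ supported in $[1/4,4]$ and equal to $1$ on $[1/2,2]$. It belongs to the Kirillov model of every $\sigma_\infty$. Combining it with the newvectors at the finite places gives a function $\phi_\sigma$ on $\Gamma_0(q_\sigma)\backslash G$ with
\[
\phi_\sigma(n(x)a(y))=\sum_{m\geq1}\frac{\lambda_\sigma(m)}{\sqrt m}W(my)e^{2\pi imx}.
\]
For the invariant probability measure, Rankin--Selberg theory gives $\|\phi_\sigma\|^2=R_\sigma\int|W|^2d^\times y$. The same formula holds for any smooth Kirillov vector in place of $W$.

The standard generators $\mathsf{e},\mathsf{h}$ of $\mathfrak{sl}_2$ act in the Kirillov model by $2\pi iy$ and $2y\,d/dy$. The Casimir element $\mathsf{h}^2/4-\mathsf{h}/2+\mathsf{e}\mathsf{f}$ acts by a scalar of size $O(C_\infty(\sigma))$. Solving for $\mathsf{f}W$ shows that it is supported in $[1/4,4]$ and is $O(T)$ there. The generator $\partial=\mathsf{e}-\mathsf{f}$ of the rotations therefore satisfies
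\begin{equation}\label{eq:norms}
\|\phi_\sigma\|^2+\|\partial\phi_\sigma\|^2\ll T^2(NT)^\varepsilon .
\end{equation}

Put $\Phi_n=\sum_{q_\sigma=n}\beta_\sigma\phi_\sigma$ and $\Phi=\sum_{n\leq N}\Phi_n$. For $1/X\leq y\leq2/X$, Parseval gives $S\leq X\int_0^1|\Phi(n(x)a(y))|^2dx$. Integrate this against $dy/y^2$, and apply the Sobolev inequality on the circle. Then
\[
S\ll\sum_{j=0}^1\int_{1/X}^{2/X}\int_0^1\int|\partial^j\Phi(n(x)a(y)k)|^2\,dk\,\frac{dx\,dy}{y^2}.
\]
Let $\mathcal{D}$ be the set of $h\in G$ with $hi$ in the standard fundamental domain for $\mathrm{PSL}_2(\mathbb{Z})$. Folding the last integral gives
\begin{equation}\label{eq:folded}
S\ll\sum_{j=0}^1\int_{\mathcal{D}}\ \sum_{\substack{\gamma\in\Gamma_\infty\backslash\mathrm{PSL}_2(\mathbb{Z})\\ \Im(\gamma hi)\geq1/X}}
\Big|\sum_{n\leq N}\partial^j\Phi_n(\gamma h)\Big|^2dh .
\end{equation}
Write $hi=x+iy$, and let $(c,d)$ be the bottom row of $\gamma$. The condition on $\gamma$ reads $(cx+d)^2+c^2y^2\leq yX$. Since $|x|\leq1/2$ and $y\geq\sqrt3/2$, it implies $|cd|\leq2X$.

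For fixed $h$, the value $\partial^j\Phi_n(\gamma h)$ depends only on $(c:d)\in\mathbb{P}_n$. This function on $\mathbb{P}_n$ is primitive. Indeed, its fiber sums over $\mathbb{P}_{n/p}$ are values of the trace of $\partial^j\Phi_n$ to level $n/p$. That trace vanishes, since each $\sigma$ involved has conductor $n$.

Apply Lemma~\ref{lem:projective} inside \eqref{eq:folded}. It gives
\[
S\ll(N^2+X)^{1+\varepsilon}\sum_{n\leq N}\big(\|\Phi_n\|^2+\|\partial\Phi_n\|^2\big).
\]
Distinct representations of conductor $n$ are orthogonal on $\Gamma_0(n)\backslash G$, so \eqref{eq:norms} proves \eqref{eq:dualsieve}.
\end{proof}

\section{Bounds for the Dual Spectrum}
The reciprocity formulas involve the modified Hecke eigenvalues
\[
\Lambda_\sigma(m):=\sum_{ab=m}\mu(a)a^{-1/2}\lambda_\sigma(b).
\]
For $(q,n)=1$, their cuspidal and continuous dual terms will be bounded in terms of
\begin{align*}
D(q,n)&:=\sum_{q_\sigma\mid n}|\Lambda_\sigma(q)|\,\mathcal{L}(\sigma)\,C_\infty(\sigma)^{-7},\\
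D_{\mathrm{Eis}}(n)&:=\sum_{f_\chi^2\mid n}\int_{\mathbb{R}}\frac{|L(1/2+it,\Pi\times\chi)|^2}{|L(1+2it,\chi^2)|^2}\frac{dt}{(1+|t|)^{15}} .
\end{align*}

\subsection{The Cuspidal Part}
\begin{lemma}\label{lem:eighth}
For $N,T\geq1$,
\[
\sum_{q_\sigma\leq N,\ C_\infty(\sigma)\leq T}\mathcal{L}(\sigma)^2\ll T^5N^{2+\varepsilon}.
\]
\end{lemma}

\begin{proof}
The representation $\Pi$ is tempered at every place and unramified at the finite places. Let $A(m,a)$ be multiplicative, with $A(p^i,p^j)$ the Schur polynomial of index $(i+j,j,0,0)$ in the Satake parameters of $\Pi_p$. Then $A(m,a)\ll(ma)^\varepsilon$. The product of the two local roots of $L_p(s,\sigma)$ is $1$ for $p\nmid q_\sigma$ and $0$ otherwise. The Cauchy identity therefore gives
\[
L(s,\Pi\times\sigma)=\sum_{(a,q_\sigma)=1}\sum_{m\geq1}\frac{A(m,a)\lambda_\sigma(m)}{(ma^2)^s}.
\]
This function is entire and self-dual, with analytic conductor $O((NT)^4)$. Its Gamma factor is holomorphic for $\Re(s)>\vartheta$.

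Put $X=(NT)^{2+\varepsilon}$. Use the approximate functional equation \cite[Theorem~5.3]{IK04} with the auxiliary function $e^{u^2}$. The terms with $ma^2>X$ are negligible. In the remaining terms, move the contour defining the weight to $\Re(u)=\varepsilon$. Stirling's formula gives
\[
\mathcal{L}(\sigma)\ll1+(NT)^\varepsilon\int_{\mathbb{R}}\sum_{a\leq\sqrt X}\frac1a
\Big|\sum_{m\leq X/a^2}\frac{A(m,a)\lambda_\sigma(m)}{m^{1/2+\varepsilon+it}}\Big|e^{-|t|}\,dt .
\]
Now apply Minkowski's inequality and Proposition~\ref{prop:sieve}. That proposition, with $X=1$, also bounds the number of $\sigma$.
\end{proof}

\begin{lemma}\label{lem:hecke}
For $(q,n)=1$,
\[
\sum_{q_\sigma\mid n}|\Lambda_\sigma(q)|^2C_\infty(\sigma)^{-7}\ll(qn)^\varepsilon(n+q^{1/2}).
\]
\end{lemma}

\begin{proof}
This is standard. It suffices to treat $\lambda_\sigma(m)$ for each $m\mid q$. Take both indices equal to $m$ in the Kuznetsov and Petersson formulas for $\Gamma_0(n)$ \cite[Chapters~14 and~16]{IK04}. Use the positive weights $(1+t^2)^{-6}$ and $k^{-12}$. Their Bessel transforms are $O(\min\{1,x^{3/4}\})$. By \eqref{eq:adjoint}, the newform in $\sigma$ has harmonic weight $\gg n^{-1}(nC_\infty(\sigma))^{-\varepsilon}$. Positivity and Weil's bound then give
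\[
\sum_{q_\sigma\mid n}\frac{\lambda_\sigma(m)^2}{C_\infty(\sigma)^7}
\ll n^{1+\varepsilon}\Big(1+\sum_{n\mid c}\frac{(m,c)^{1/2}}{c^{1/2-\varepsilon}}\Big(\frac mc\Big)^{1/2+2\varepsilon}\Big).
\]
Since $(m,n)=1$, this is $O((mn)^{\varepsilon}(n+m^{1/2}))$ after renaming $\varepsilon$.
\end{proof}

\begin{prop}\label{prop:dual}
For $q,N\geq1$,
\[
\sum_{n\leq N,\ (n,q)=1}\frac{D(q,n)^2}{n}\ll(qN)^\varepsilon\big(N^2+q^{1/2}N\big).
\]
\end{prop}

\begin{proof}
Put $B(n)=\sum_{q_\sigma\mid n}\mathcal{L}(\sigma)^2C_\infty(\sigma)^{-7}$. Apply Lemma~\ref{lem:eighth} in dyadic ranges of $q_\sigma$ and $C_\infty(\sigma)$. For $M\geq1$ it gives
\[
\sum_{n\leq M}B(n)\leq M\sum_{q_\sigma\leq M}\frac{\mathcal{L}(\sigma)^2}{q_\sigma C_\infty(\sigma)^7}\ll M^{2+\varepsilon}.
\]
By Cauchy--Schwarz and Lemma~\ref{lem:hecke},
\[
n^{-1}D(q,n)^2\ll(qn)^\varepsilon(1+q^{1/2}/n)B(n).
\]
Partial summation completes the proof.
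\end{proof}

\subsection{The Continuous Part}
\begin{lemma}\label{lem:eis}
We have $D_{\mathrm{Eis}}(n)\ll n^{1+\varepsilon}$.
\end{lemma}

\begin{proof}
Fix $f$ with $f^2\mid n$, and put $Z=f(1+|t|)$. For $f_\chi=f$, the approximate functional equation for $L(1/2+it,\Pi\times\chi)$ has length $Z^{2+\varepsilon}$. Orthogonality of the characters modulo $f$ gives
\[
\sum_{f_\chi=f}|L(1/2+it,\Pi\times\chi)|^2\ll Z^\varepsilon(f+Z^2).
\]
Also $|L(1+2it,\chi^2)|\gg Z^{-\varepsilon}$. Integrate in $t$ and sum over $f$.
\end{proof}

\part{Reciprocity and Amplification}

\section{The Amplified Moment}
In this section implied constants may also depend on $T$. The \emph{spectrum of level $n$} consists of the $\sigma\in\mathcal{A}$ with $q_\sigma\mid n$, together with the representations $\chi|\cdot|^{it}\boxplus\overline{\chi}|\cdot|^{-it}$ with $f_\chi^2\mid n$ and $t\in\mathbb{R}$.

\subsection{The Reciprocity Input}
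The next proposition collects what we take from \cite{BK19} and \cite{Yan25}. The factor $\Lambda_\sigma(q)$ is kept inside the dual sum.

\begin{prop}\label{prop:reciprocity}
In settings \textup{(P)} and \textup{(S)}, there are a positive measure $\nu_q$ and a complex measure $\nu_q'$ on the spectrum of level $q$ with the following properties.
\begin{itemize}
\item[(a)] For $\sigma\in\mathcal{F}(q,T)$ we have $\nu_q(\{\sigma\})\gg q^{-\varepsilon}\mathcal{L}(\sigma)$.
\item[(b)] The total variation of $\nu_q'$ is $O(q^\varepsilon)$.
\item[(c)] For every $n$ coprime to $q$,
\[
\int\lambda_\sigma(n)\,d(\nu_q+\nu_q')\ll(qn)^\varepsilon\big(qn^{-1/2}+q^{1/2}n^{1/2}+q^{1/2}n^{-1/2}D(q,n)\big).
\]
\end{itemize}
\end{prop}

\begin{proof}
Write $\int_{(n)}d\sigma$ for integration over the spectrum of level $n$. The measure is counting measure on the cuspidal part and a constant multiple of $dt$ on the continuous part. On the continuous part, $L(1,\Ad\sigma)$ stands for $|L(1+2it,\chi^2)|^2$, and $\Lambda_\sigma(q)\ll q^\varepsilon$. By \eqref{eq:adjoint} and Lemma~\ref{lem:eis},
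\begin{equation}\label{eq:fulldual}
D^*(q,n):=\int_{(n)}\frac{|\Lambda_\sigma(q)|\,\mathcal{L}(\sigma)}{L(1,\Ad\sigma)C_\infty(\sigma)^{15/2}}\,d\sigma
\ll(qn)^\varepsilon\big(D(q,n)+n\big).
\end{equation}

\smallskip
\noindent\emph{Setting \textup{(P)}.}
Choose an admissible test function $\mathfrak{h}$ that is positive on the whole spectrum; such functions are constructed in \cite[\S6]{BK19}. For $(b,q)=1$, put
\[
M_{q,b}=\frac{\varphi(q)}{q^2b^{1/2}}\int_{(q)}\Lambda_\sigma(b)\,
\frac{\mathcal{L}(\sigma)\widetilde{L}_q(\sigma)\mathfrak{h}(\sigma)}{L(1,\Ad\sigma)}\,d\sigma .
\]
Here $\widetilde{L}_q$ is the local correction factor of \cite{BK19}. Since $\pi$ is tempered, \cite[Lemma~1]{BK19} states that $\widetilde{L}_m(\sigma)\ll m^\varepsilon$ at every level $m$. It also states that $\widetilde{L}_m(\sigma)=1$ for cuspidal $\sigma$ of conductor $m$.

Apply \cite[Theorem~1]{BK19} at $s=w=1/2$. It writes $M_{q,b}$ as a main term of size $O((qb)^\varepsilon(b^{-1}+q^{-1}))$ plus two moments with $q$ and $b$ interchanged. The Archimedean weights in these moments are $O(C_\infty(\sigma)^{-15/2})$. Thus
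\[
M_{q,b}\ll(qb)^\varepsilon\big(b^{-1}+q^{-1}+b^{-1}q^{-1/2}D^*(q,b)\big).
\]
Consider the measure against which $\Lambda_\sigma(b)$ is integrated above. Let $\nu_q$ be its restriction to conductor $q$, and $\nu'_q$ its restriction to conductor $1$. Then (a) follows from \eqref{eq:adjoint}, and (b) from convexity and Weyl's law. Since $\lambda_\sigma(n)=\sum_{ab=n}a^{-1/2}\Lambda_\sigma(b)$, the integral in (c) is
\[
\frac{q^2}{\varphi(q)}\sum_{ab=n}\Big(\frac ba\Big)^{1/2}M_{q,b}
\ll(qn)^\varepsilon\big(qn^{-1/2}+n^{1/2}+q^{1/2}n^{-1/2}D^*(q,n)\big).
\]
Now use \eqref{eq:fulldual}.

\smallskip
\noindent\emph{Setting \textup{(S)}.}
We use Yang's twisted fourth moment at the central point \cite[Theorem~D and (15.1)]{Yan25}, with $F=\mathbb{Q}$. Let $h$ be a smooth, compactly supported, bi-$\mathrm{O}(2)$-invariant function on $\mathrm{GL}_2(\mathbb{R})$. The formula reads
\[
\int_{(q)}\lambda_\sigma(n)\frac{\mathcal{L}(\sigma)H_q(\sigma)}{L(1,\Ad\sigma)}\,d\sigma
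=\mathcal{M}(q,n)+\frac{q^{1/2}}{n^{1/2}}\int_{(n)}\Lambda_\sigma(q)\frac{\mathcal{L}(\sigma)H_n^\vee(\sigma)}{L(1,\Ad\sigma)}\,d\sigma ,
\]
where $\mathcal{M}$ is the sum of the generic, degenerate, and residual terms. The estimates of \cite[\S15.2 and Appendix~B]{Yan25} are
\[
\mathcal{M}(q,n)\ll_h(qn)^\varepsilon(qn^{-1/2}+n^{1/2}),\qquad
H_n^\vee(\sigma)\ll_{h,B}n^\varepsilon C_\infty(\sigma)^{-B}
\]
for every $B>0$. Together with \eqref{eq:fulldual}, they give (c) with $\nu_q'=0$, where $\nu_q$ is the measure on the left-hand side.

It remains to check positivity. The weight $H_q$ is supported on spherical $\sigma_\infty$. By \cite[\S14.1 and Appendix~A]{Yan25}, it is a positive constant times
\[
\frac{L_\infty(1/2,\sigma)^4}{L_\infty(1,\Ad\sigma)}\,\mathcal{S}h(\sigma_\infty)
\prod_{p\mid q,\ p\nmid q_\sigma}\Big(\frac{8}{1+p^{-1}+p^{-1/2}\lambda_\sigma(p)}-1\Big),
\]
where $\mathcal{S}h$ is the spherical transform. Each denominator in the product lies in $(0,3]$, so each factor exceeds $1$. Take $h=h_0*h_0^*$, where $h_0\geq0$ has integral one and is supported sufficiently close to $\mathrm{O}(2)$. Then $\mathcal{S}h\geq0$ on the unitary spectrum, and $\mathcal{S}h\geq1/2$ when $C_\infty(\sigma)\leq T$. This proves positivity and (a).
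\end{proof}

\subsection{Proof of Theorem~\ref{thmB}}\label{sec:proofB}
We may assume that $x_\ell$ is supported on $\ell\leq L$ coprime to $q$, and that $\sum|x_\ell|^2=1$. The Hecke relations give, on the whole spectrum of level $q$,
\[
\Big|\sum_\ell x_\ell\lambda_\sigma(\ell)\Big|^2=\sum_{\substack{n\leq L^2\\(n,q)=1}}y_n\lambda_\sigma(n),\qquad
y_n=\sum_{\ell_1\ell_2=n}\sum_dx_{d\ell_1}\overline{x_{d\ell_2}} .
\]
Put $z_\ell=(\sum_d|x_{d\ell}|^2)^{1/2}$. Then $|y_n|\leq\sum_{\ell_1\ell_2=n}z_{\ell_1}z_{\ell_2}$ and $\sum z_\ell^2\ll L^\varepsilon$. Hence $\sum|y_n|^2\ll L^\varepsilon$.

Multiply Proposition~\ref{prop:reciprocity}(c) by $y_n$ and sum over $n$. Cauchy--Schwarz and Proposition~\ref{prop:dual} with $N=L^2$ give
\[
\int\Big|\sum_\ell x_\ell\lambda_\sigma(\ell)\Big|^2d(\nu_q+\nu_q')
\ll(qL)^\varepsilon\big(q+q^{1/2}L^2+q^{3/4}L\big).
\]
The third term is the geometric mean of the first two. The integrand is $O(L^{1+2\vartheta+\varepsilon})$ pointwise, so by (b) the measure $\nu_q'$ contributes $O(q^\varepsilon L^2)$. The theorem follows from (a) and the positivity of $\nu_q$. \qed

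\section{Optimal Amplifiers}\label{sec:amp}
Fix $0<\eta<1/2$. For $Q\geq2$, put $P=Q^\eta$, and let $\mathcal{P}$ be the set of primes in $(P,P^2]$. Call $\sigma\in\mathcal{A}^\flat$ \emph{$Q$-lacunary} if $C(\sigma)\leq Q^2$ and
\begin{equation}\label{eq:lacunary}
\sum_{p\in\mathcal{P},\ p\nmid q_\sigma}\frac{\lambda_\sigma(p)^2}{p}<\frac13 .
\end{equation}

\begin{prop}\label{prop:lacunary}
The number of $Q$-lacunary representations is $O_\eta(1)$.
\end{prop}
The proof occupies \S\ref{sec:RS} and \S\ref{sec:count}. Only finitely many $\sigma$ have bounded analytic conductor, so we assume that $Q$ is large in terms of $\eta$.

\subsection{Rankin--Selberg Estimates}\label{sec:RS}
Let $\sigma,\sigma'\in\mathcal{A}^\flat$ have analytic conductor at most $Q^2$. Each $\sigma_p$ is unramified or an unramified twist of Steinberg. Twisting by a character ramified at $p$ therefore makes the conductor divisible by $p^2$. In particular, $\sigma'\not\simeq\sigma\otimes\chi$ for every nontrivial quadratic $\chi$. It follows that $\Ad\sigma$ is cuspidal \cite{GJ78}. It also follows that $\Ad\sigma\simeq\Ad\sigma'$ only when $\sigma=\sigma'$ \cite[Theorem~4.1.2]{Ram00}.

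Thus $L(s,\Ad\sigma\times\Ad\sigma')$ has a simple pole at $s=1$ if $\sigma=\sigma'$, and no other pole in $\Re(s)>1/2$. On $\Re(s)=31/32$ it is $O((Q(1+|s|))^{A})$ by convexity, with $A$ absolute.

Let $a_\sigma$ be the multiplicative function supported on squarefree integers with
\[
a_\sigma(p)=\lambda_\sigma(p)^2-1\quad(p\nmid q_\sigma),\qquad a_\sigma(p)=0\quad(p\mid q_\sigma).
\]
For squarefree $d$, define $H_d$ by
\begin{equation}\label{eq:factorization}
\sum_{d\mid n}\frac{a_\sigma(n)a_{\sigma'}(n)}{n^s}=L(s,\Ad\sigma\times\Ad\sigma')H_d(s).
\end{equation}
The local roots of this $L$-function have modulus at most $p^{4\vartheta}$. For $\Re(s)\geq31/32$ and $p\nmid dq_\sigma q_{\sigma'}$, the Euler factor of $H_d$ is therefore
\[
1+O(p^{8\vartheta-2\Re(s)})=1+O(p^{-17/16}).
\]
The other Euler factors are $O(1)$. Hence $H_d$ is holomorphic and $O(dQ)$ in that half-plane.

\begin{lemma}\label{lem:residue}
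Put $\kappa_\sigma=\Res_{s=1}\sum_na_\sigma(n)^2n^{-s}$ and $V_\sigma=\prod_{p\leq P}(1+a_\sigma(p)^2/p)$. Then
\[
\sum_{p\leq Q}\frac{a_\sigma(p)^2\log p}{p}\ll\log Q,\qquad \kappa_\sigma\ll_\eta\frac{V_\sigma}{\log Q}.
\]
\end{lemma}

\begin{proof}
Write $Z(s)=L(s,\Ad\sigma\times\Ad\sigma)$ and $s_0=1+1/\log Q$. The Hadamard factorization gives
\begin{equation}\label{eq:logderivative}
-\frac{Z'}{Z}(s)\leq\frac1{s-1}+O(\log Q)\qquad(1<s\leq2).
\end{equation}
The Dirichlet coefficients on the left are nonnegative \cite{HR95}. Hence
\begin{equation}\label{eq:primes}
\sum_pa_\sigma(p)^2p^{-s_0}\log p\ll\log Q,
\end{equation}
which proves the first assertion.

Integrating \eqref{eq:logderivative} over $(1,s_0]$ gives $\Res_{s=1}Z(s)\ll Z(s_0)/\log Q$. On $[1,s_0]$ the function $H_1$ is positive, and its Euler product shows that $H_1'/H_1\ll1+\log q_\sigma$. Therefore $H_1(1)\ll H_1(s_0)$, and \eqref{eq:factorization} gives
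\[
\kappa_\sigma\ll\frac1{\log Q}\prod_p\big(1+a_\sigma(p)^2p^{-s_0}\big).
\]
The primes $p\leq P$ contribute at most $V_\sigma$. By \eqref{eq:primes}, the others contribute at most $\exp(O(1/\eta))$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:lacunary}}\label{sec:count}
\subsubsection{Sieve weights}
When $\sigma=\sigma'$, the residue of \eqref{eq:factorization} at $s=1$ is $\kappa_\sigma\omega_\sigma(d)$, where
\[
\omega_\sigma(d)=\prod_{p\mid d}\frac{a_\sigma(p)^2}{p+a_\sigma(p)^2}.
\]
Let $\mathfrak{P}$ be the product of the primes $p\leq P$, and put $R=Q^B$. Selberg's construction \cite[\S6.5]{IK04} gives real numbers $\rho_\sigma(d)$, supported on $d\mid\mathfrak{P}$ with $d\leq R$, such that $\rho_\sigma(1)=1$, $|\rho_\sigma(d)|\leq1$, and
\[
\sum_{d_1,d_2}\rho_\sigma(d_1)\rho_\sigma(d_2)\omega_\sigma([d_1,d_2])=\frac1{J_\sigma},\qquad
J_\sigma=\sum_{d\mid\mathfrak{P},\ d\leq R}\frac{a_\sigma(d)^2}{d}.
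\]
By Lemma~\ref{lem:residue},
\[
\sum_{d\mid\mathfrak{P}}\frac{a_\sigma(d)^2}{d}\log d=V_\sigma\sum_{p\leq P}\omega_\sigma(p)\log p\ll V_\sigma\log Q .
\]
The terms with $d>R$ thus contribute $O(V_\sigma/B)$ to $V_\sigma=\sum_{d\mid\mathfrak{P}}a_\sigma(d)^2/d$. Fix an absolute constant $B$ for which $J_\sigma\geq V_\sigma/2$, and set
\[
u_\sigma(n):=a_\sigma(n)\sum_{d\mid n}\rho_\sigma(d).
\]
Then $u_\sigma(n)=a_\sigma(n)$ whenever $(n,\mathfrak{P})=1$.

\subsubsection{Near orthogonality}
Choose an even integer $r=r(\eta)$ such that $Y:=P^r$ satisfies $Y^{1/64}\geq R^4Q^{A+2}$. Put
\[
w(n):=e^{-n/Y^3}-e^{-n/Y^{1/2}}=\frac1{2\pi i}\int_{(2)}\Gamma(z)\big(Y^{3z}-Y^{z/2}\big)n^{-z}\,dz .
\]
This weight is nonnegative, and it is at least $1/2$ on $[Y,Y^2]$. The function $\Gamma(z)(Y^{3z}-Y^{z/2})$ is holomorphic for $\Re(z)>-1$, with value $\frac52\log Y$ at $z=0$.

Expand the sieve weights, insert \eqref{eq:factorization} with $d=[d_1,d_2]\leq R^2$, and move the contour to $\Re(z)=-1/32$. We obtain
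\[
\sum_n\frac{w(n)}{n}u_\sigma(n)u_{\sigma'}(n)
=\mathbf{1}_{\sigma=\sigma'}\frac{5\kappa_\sigma\log Y}{2J_\sigma}+O\big(R^4Q^{A+1}Y^{-1/64}\big).
\]
The main term is $O_\eta(1)$ by Lemma~\ref{lem:residue}, and the error is $O(Q^{-1})$. For $K$ distinct representations $\sigma_1,\dots,\sigma_K$, it follows that
\begin{equation}\label{eq:gram}
\sum_{Y\leq n\leq Y^2}\frac1n\Big|\sum_{i=1}^Ku_{\sigma_i}(n)\Big|^2\ll_\eta K+\frac{K^2}{Q}.
\end{equation}

\subsubsection{The common bias}
Let $\sigma$ be $Q$-lacunary. We have $\sum_{p\in\mathcal{P}}1/p=\log2+o(1)$, and at most $2/\eta$ primes of $\mathcal{P}$ divide $q_\sigma$. Since $\log2>2/3$, \eqref{eq:lacunary} gives
\[
\sum_{p\in\mathcal{P}}\frac{a_\sigma(p)}{p}\leq-\frac13 .
\]
Lemma~\ref{lem:residue} gives $\sum_{p\in\mathcal{P}}a_\sigma(p)^2/p\ll_\eta1$. Hence $\sum_{p\in\mathcal{P}}|a_\sigma(p)|/p\ll_\eta1$ and $\sum_{p\in\mathcal{P}}a_\sigma(p)^2/p^2\ll_\eta P^{-1}$.

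Let $\mathcal{N}\subset[Y,Y^2]$ be the set of products of $r$ distinct primes of $\mathcal{P}$. As $r$ is even,
\[
\sum_{n\in\mathcal{N}}\frac{u_\sigma(n)}{n}
=\frac1{r!}\Big(\sum_{p\in\mathcal{P}}\frac{a_\sigma(p)}{p}\Big)^r+O_\eta(P^{-1})\gg_\eta1 .
\]
Sum this over $K$ distinct lacunary representations. Since $\sum_{n\in\mathcal{N}}1/n\leq1$, Cauchy--Schwarz and \eqref{eq:gram} give $K^2\ll_\eta K+K^2/Q$. Thus $K\ll_\eta1$ for large $Q$. \qed

\subsection{Proof of Theorem~\ref{thmC}}\label{sec:proofC}
We may assume $\varepsilon<1$. Take $\eta=\varepsilon/3$ and $Q_j=2^{2^j}$, and define
\[
\mathcal{E}'_\varepsilon:=\bigcup_{j\geq0}\big\{\sigma\in\mathcal{A}^\flat:\ Q_j<C(\sigma)\leq Q_j^2,\ \sigma\text{ is $Q_j$-lacunary}\big\}.
\]
An interval $(Q,Q^2]$ meets at most two of these ranges, so Proposition~\ref{prop:lacunary} gives \eqref{eq:sparse}.

Let $\sigma\in\mathcal{A}^\flat\setminus\mathcal{E}'_\varepsilon$. If $C(\sigma)$ is bounded in terms of $\varepsilon$, the term $\ell=1$ suffices. Otherwise take $Q=Q_j$ with $Q<C(\sigma)\leq Q^2$. Since \eqref{eq:lacunary} fails, there is $P_1\in[P,P^2]$ for which the set $\mathcal{P}_1$ of primes $p\in(P_1,2P_1]$ not dividing $q_\sigma$ satisfies
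\[
S_1:=\sum_{p\in\mathcal{P}_1}\lambda_\sigma(p)^2\gg\frac{P_1}{\log Q}.
\]
Each term is $O(P_1^{2\vartheta})$, which is $o(S_1)$.

Put $k=\lfloor\log L/\log(2P_1)\rfloor$, so that $k\leq2/\eta$. Every product of $k$ distinct primes of $\mathcal{P}_1$ is at most $L$. Therefore
\[
\sum_{\substack{\ell\leq L\\(\ell,q_\sigma)=1}}\lambda_\sigma(\ell)^2\geq\frac{(S_1/2)^k}{k!}
\gg_\eta\frac{L}{P^2(\log Q)^{2/\eta}}\gg_\eta LQ^{-3\eta}\geq L\,C(\sigma)^{-\varepsilon}.
\]
This proves the theorem. \qed

\section{Proofs of the Main Results}\label{sec:final}

\begin{proof}[Proof of Theorem~\ref{thmA}]
Put $\mathcal{E}_\varepsilon=\mathcal{E}'_{\varepsilon/2}$. Let $\sigma\notin\mathcal{E}_\varepsilon$ be as in (i) or (ii), and put $q=q_\sigma$. Then $\sigma\in\mathcal{F}(q,T)$ in setting (P) or (S). Apply Theorem~\ref{thmB} with $L=q^{1/4}$ and $x_\ell=\lambda_\sigma(\ell)\mathbf{1}_{(\ell,q)=1}$. All terms are nonnegative, so we may keep only the one belonging to $\sigma$. This gives
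\[
\mathcal{L}(\sigma)\sum_{\substack{\ell\leq q^{1/4}\\(\ell,q)=1}}\lambda_\sigma(\ell)^2\ll q^{1+\varepsilon/2}.
\]
By Theorem~\ref{thmC}, the sum is $\gg_{T,\varepsilon}q^{1/4-\varepsilon/2}$. Hence $\mathcal{L}(\sigma)\ll q^{3/4+\varepsilon}$. The choice $\pi=\mathbf{1}\boxplus\mathbf{1}\boxplus\mathbf{1}$ gives (i), and $\pi=\Ad g$ gives (ii).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:abelian}]
We have $L(A,1)=\prod_{i=1}^dL(1/2,\sigma_i)$, where the $\sigma_i$ correspond to distinct newforms of weight $2$ and level $q$. They have the same analytic conductor, so at most $O_\varepsilon(1)$ of them lie in $\mathcal{E}_\varepsilon$. Use convexity for those factors and Theorem~\ref{thmA} for the rest.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sixteen}]
Outside $\mathcal{E}_\varepsilon$, bound eight factors by Theorem~\ref{thmA} and sum the other eight by Lemma~\ref{lem:eighth}. This gives $O(Q^{7/2+9\varepsilon})$. There are $O_{T,\varepsilon}(\log\log3Q)$ remaining terms. By \cite[Theorem~4]{BK19}, each has $L(1/2,\sigma)\ll Q^{1/4-25/768+\varepsilon}$. Since $16(1/4-25/768)<7/2$, their contribution is acceptable.
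\end{proof}

\end{document}
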